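\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\p}{\partial}
\newcommand{\ed}{\mathrm d}
\newcommand{\ex}{\mathrm e}
\newcommand{\im}{\mathbf i}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\nnn}{\mathbf n}

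\begin{document}

\title[Suitability of spectral Galerkin solutions]{Suitability of spectral Galerkin solutions for Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galerkin approximations of the 3D Navier--Stokes system, built on the eigenfunctions of the Stokes operator, are studied for data of finite energy. Every limit is shown to satisfy the local energy inequality, and hence to be a suitable weak solution. For the Torus this answers the question of whether the Fourier--Galerkin method produces suitable solutions. The result is proven on every closed three-dimensional manifold and, under Lions boundary conditions, for the Rectangle, Cylinder, and Hemisphere.
\end{abstract}

\maketitle

{\tiny
\tableofcontents
}

\section{Introduction}
Let $\Omega=\T^3$ be a flat three-dimensional torus and let $T>0$. A viscous incompressible fluid in $(0,T)\times\Omega$ is governed by
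\begin{equation}\label{sys-flat}
\p_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=f,\qquad \diver u=0,\qquad u(0)=u_0,
\end{equation}
with velocity $u$, pressure $p$, viscosity $\nu>0$, and a given force $f$. More generally, $\Omega$ may be a closed (compact, connected, boundaryless) Riemannian manifold of dimension three. The system then becomes
\begin{equation}\label{sys-riem}
\p_tu+\nabla_uu+\nu\Delta_\Omega u+\nabla p=f,\qquad \diver u=0,\qquad u(0)=u_0,
\end{equation}
where $\nabla_uu$ is the covariant derivative and $\Delta_\Omega\ge0$ is the Hodge Laplacian.

The usual construction of global weak solutions follows Hopf~\cite{Hopf51}. One takes the orthogonal projection $P$ onto the first eigenfunctions of the Stokes operator~$A$, solves the finite-dimensional system
\begin{equation}\label{sys-gal}
\dot u+\nu Au+P(\nabla_uu-f)=0,\qquad u(0)=Pu_0,
\end{equation}
and lets the rank of $P$ go to infinity along a subsequence. On the Torus, $P$ keeps the Fourier modes with $|k|\le N$, and \eqref{sys-gal} is the Fourier--Galerkin method.

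The partial regularity theory of Scheffer~\cite{Scheffer77} and of Caffarelli, Kohn, and Nirenberg~\cite{CKN82} applies only to weak solutions that are \emph{suitable}. In the flat case this means that, in the sense of distributions,
\begin{equation}\label{lei-flat}
\p_t\tfrac{|u|^2}{2}+\diver\Bigl(\bigl(\tfrac{|u|^2}{2}+p\bigr)u\Bigr)-\nu\Delta\tfrac{|u|^2}{2}+\nu|\nabla u|^2\le f\cdot u.
\end{equation}
The derivation of~\eqref{lei-flat} requires testing the equation with $\phi u$, where $\phi$ is a cut-off function. This cannot be done in~\eqref{sys-gal}, because $\phi u$ is not in the range of~$P$. Whether the limits of~\eqref{sys-gal} are nevertheless suitable is a question as old as the notion itself; see the accounts in~\cite{Guermond06,BCI07,Guermond08,BerselliSpirito17}. Our purpose is to show that they are.

Suitability is known for schemes that regularize the equation, such as retarded mollification~\cite{CKN82} and hyperviscosity~\cite{Beirao85}. Guermond proved it for Galerkin methods whose spaces have a discrete commutator property, first on the Torus~\cite{Guermond06} and then under no-slip conditions~\cite{Guermond07}. Finite elements have this property, but spaces of trigonometric polynomials do not. For the Fourier--Galerkin method, Biryuk, Craig, and Ibrahim~\cite{BCI07} obtained a conditional result. Berselli and Spirito~\cite{BerselliSpirito17} obtained suitable limits after adding a Voigt term whose size is tied to~$N$. To our knowledge, the case of the unmodified system~\eqref{sys-gal} has remained open. Smooth forcing does not make the question void, in view of the recent results on blow-up (cf.~\cite{LeiRen26}).

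Here we prove that, for $u_0$ and $f$ that are merely square integrable, \emph{every} limit of~\eqref{sys-gal} is suitable. This holds on the Torus and on any closed three-dimensional manifold. It also holds, up to the boundary, in the Rectangle, Cylinder, and Hemisphere under Lions boundary conditions. Moreover, the error in the local energy balance of~\eqref{sys-gal} is $O(N^{-1/4})$ when $u_0\in H^{1/4}$. We do not treat no-slip conditions, nor the truncation of Fourier modes to cubes (see Remark~\ref{R:limits}).

We start from the method used by Phan and Rodrigues~\cite{PhanRod17} to prove Gevrey regularity, which builds on~\cite{FoiasTemam89,CRT99}. There the nonlinearity is split into interactions of three eigenspaces. A triangle inequality for the square roots of the eigenvalues selects the triples that interact, and these are summed by means of $L^\infty$ bounds on the eigenspaces. We apply this scheme to the product $\phi u$. The triangle inequality confines the error in the local energy balance to a shell of width $O(1)$ around the cut-off frequency~$N$. Combined with the energy estimate, the $L^\infty$ bound on that shell shows that the error is bounded, but not that it is small.

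The missing smallness comes from a second observation. The nonlinearity is bounded in $L^2((0,T),L^1)$, and the energy spectrum of an $L^1$ field varies slowly from one shell to the next. Hence the last shell cannot be much more excited than the $\sqrt N$ shells just below it, and all of these must share a finite amount of dissipation. The kernel bounds behind this observation are of a classical type. They are related to spherical averages of Fourier transforms of measures~\cite{Mattila87} and to the wave equation method for spectral clusters~\cite{Hormander68,Sogge88}.

\medskip
Section~\ref{S:prelim} introduces the Galerkin system, states two assumptions on the spectral decomposition, and derives from them an inequality for $L^1$ fields. Section~\ref{S:lei} proves the main theorem under these assumptions, and Section~\ref{S:conseq} draws some consequences. In Section~\ref{S:examples} the assumptions are checked for the Torus and for all closed manifolds, and domains with boundary are treated by reflection. The Appendix contains the kernel estimate.

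\medskip\noindent
{\bf Notation.}
We set $\N\coloneqq\{0,1,2,\dots\}$. The spaces $L^q$ and $H^s$ consist of vector fields on $\Omega$, or of functions when the context requires it. The norm of a space $X$ is $|\cdot|_X$, the scalar product of $L^2$ is $(\cdot,\cdot)$, and $\|\cdot\|$ is the operator norm in $L^2$. We abbreviate $L^2_tX\coloneqq L^2((0,T),X)$. A dot between vector fields denotes the Riemannian scalar product. The letter $C$ denotes positive constants that never depend on the truncation~$P$.

\section{Preliminaries}\label{S:prelim}
\subsection{The Galerkin system}\label{sS:gal}
Let $\Omega$ be a closed three-dimensional Riemannian manifold. Let $H\coloneqq\{u\in L^2\mid\diver u=0\}$ and let $\Pi$ be the orthogonal projection of $L^2$ onto $H$. It commutes with $\Delta_\Omega$, and the Stokes operator $A$ is the restriction of $\Delta_\Omega$ to $H$. We fix an orthonormal basis $(W_k)$ of $H$ with $AW_k=\lambda_kW_k$ and $0\le\lambda_1\le\lambda_2\le\dots$. We put
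\[
\Lambda\coloneqq\Delta_\Omega^{1/2},\qquad \CC\coloneqq\Lambda^2\Pi .
\]
Note that $\CC=\curl\curl$ is a differential operator of order two.

For $n\in\N$, let $E_n$ be the spectral projection of $\Lambda$ for the interval $(n-1,n]$, which we call the $n$th \emph{shell}. Let $S_n\coloneqq E_0+\dots+E_n$. These projections have finite rank and smooth range, so they also act on $L^1$.

By a \emph{truncation of order $N$}, where $N\ge1$ is an integer, we mean an orthogonal projection $P$ in $L^2$ that commutes with $\Lambda$ and satisfies
\[
S_{N-1}H\subseteq PL^2\subseteq S_NH.
\]
For instance, if $\lambda_j>0$, the projection onto the span of $W_1,\dots,W_j$ is a truncation of order $\lceil\lambda_j^{1/2}\rceil$.

Let $u_0\in H$ and $f\in L^2_tH$; a gradient part in $f$ would only change the pressure. For a truncation $P$, we denote by $u_P$ the solution of~\eqref{sys-gal}, and we set
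\[
F_P\coloneqq\nabla_{u_P}u_P-f.
\]
The energy identity $\frac12\frac{\ed}{\ed t}|u_P|_{L^2}^2+\nu|\Lambda u_P|_{L^2}^2=(f,u_P)$ shows that $u_P$ exists on $[0,T]$. Together with $|\nabla_uu|_{L^1}\le|u|_{L^2}|\nabla u|_{L^2}$, it gives
\begin{equation}\label{energy}
|u_P|_{L^\infty((0,T),L^2)}+|u_P|_{L^2_tH^1}+|F_P|_{L^2_tL^1}\le C.
\end{equation}

We will work under two assumptions.

\begin{assumption}\label{A:tri}
There are $m\in\N$ and $C>0$ such that, for every smooth function $\phi$ on $\Omega$ and all $l,n\in\N$,
\[
\|E_l\,\phi\,E_n\|\le C|\phi|_{C^m}(1+|l-n|)^{-4}.
\]
\end{assumption}

\begin{assumption}\label{A:slow}
There are a Schwartz function $\chi\ge0$ on $\R$, with $\chi\ge1$ on $[-1,0]$, and a constant $C>0$ such that, for all $r\ge0$ and $G\in L^1$,
\[
|\chi'(\Lambda-r)\,\CC G|_{L^\infty}\le C(1+r)^3|G|_{L^1}.
\]
\end{assumption}

\begin{remark}
Assumption~\ref{A:tri} is the triangle inequality for interacting eigenspaces from~\cite{PhanRod17}, with the fixed function $\phi$ as one of the three factors. In Assumption~\ref{A:slow}, counting the eigenvalues in a shell would only give the power $(1+r)^4$. The gain of one power is due to $\int_\R\chi'=0$ and to the curvature of the shells. Both assumptions hold on every closed three-dimensional manifold, as we show in Section~\ref{S:examples}.
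\end{remark}

\subsection{Some auxiliary results}
The next lemma compares the energy of an $L^1$ field in one shell with its energy in the shells \emph{below} that one.

\begin{lemma}\label{L:static}
Let Assumption~\ref{A:slow} hold. Then, for all $G\in L^1$,
\begin{align}
|E_l\Pi G|_{L^2}&\le Cl\,|G|_{L^1},&&\text{if }l\ge2,\label{cluster}\\
|E_n\Pi G|_{L^2}^2&\le Cn^{-5/2}|\Lambda S_{n-1}\Pi G|_{L^2}^2+Cn^{3/2}|G|_{L^1}^2,&&\text{if }n\ge16.\label{oneside}
\end{align}
\end{lemma}

\begin{proof}
For $r\ge0$ define
\[
q(r)\coloneqq\bigl(\chi(\Lambda-r)\CC G,\,G\bigr)=\sum_k\chi(\lambda_k^{1/2}-r)\,\lambda_k\,(G,W_k)^2.
\]
The operator $\chi(\Lambda)\CC$ maps $H^{-2}\supset L^1$ continuously into $H^2\subset L^\infty$. This fact and Assumption~\ref{A:slow} give
\begin{equation}\label{qprime}
q(0)\le C|G|_{L^1}^2,\qquad |q'(r)|\le C(1+r)^3|G|_{L^1}^2.
\end{equation}
Hence $q(r)\le C(1+r)^4|G|_{L^1}^2$. On the other hand, the properties of $\chi$ imply
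\begin{equation}\label{qlower}
(l-1)^2|E_l\Pi G|_{L^2}^2\le q(l),\qquad l\ge1,
\end{equation}
and \eqref{cluster} follows.

Now let $n\ge16$ and $L\coloneqq\sqrt n$, so that $L\ge4$ and $n-2L>0$. By~\eqref{qprime}, we have $q(n)\le q(r)+CLn^3|G|_{L^1}^2$ for every $r\in[n-2L,n-L]$. Averaging in $r$, we find
\begin{equation}\label{qaver}
q(n)\le\frac1L\sum_k\mu(\lambda_k^{1/2})\,\lambda_k\,(G,W_k)^2+CLn^3|G|_{L^1}^2,
\end{equation}
where $\mu(s)\coloneqq\int_{n-2L}^{n-L}\chi(s-r)\,\ed r$.

Since $\mu\le\int_\R\chi$, the terms with $\lambda_k^{1/2}\le n-1$ contribute at most $C|\Lambda S_{n-1}\Pi G|_{L^2}^2$ to the sum. If $s\in(l-1,l]$ with $l\ge n$, then
\[
\mu(s)\le\int_{l-n+L-1}^{\infty}\chi\le C(l-n+L)^{-6}.
\]
Moreover $l=L^2+(l-n)\le L(l-n+L)$. Thus, by~\eqref{cluster}, the remaining terms contribute at most
\[
C\sum_{l\ge n}(l-n+L)^{-6}\,l^4\,|G|_{L^1}^2\le CL^4\sum_{l\ge n}(l-n+L)^{-2}|G|_{L^1}^2\le CL^3|G|_{L^1}^2.
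\]
Inserting both bounds in~\eqref{qaver}, we get
\[
q(n)\le Cn^{-1/2}|\Lambda S_{n-1}\Pi G|_{L^2}^2+Cn^{7/2}|G|_{L^1}^2.
\]
Now \eqref{oneside} follows from~\eqref{qlower}.
\end{proof}

\section{The local energy inequality}\label{S:lei}
\subsection{Suitable solutions and main theorem}
Let $u\colon[0,T]\to H$ be weakly continuous, with $u\in L^2_tH^1$. By interpolation, $u\in L^{10/3}((0,T)\times\Omega)$. The \emph{pressure} of $u$ is the function $p$ with zero average that solves
\[
-\Delta p=\diver\diver(u\otimes u),
\]
where $\Delta=\diver\nabla$. The map $u\otimes u\mapsto p$ is bounded in $L^q$ for $1<q<\infty$, so $p\in L^{5/3}((0,T)\times\Omega)$.

For $t\in[0,T]$ and a Lipschitz function $\phi$ on $[0,T]\times\Omega$, we define the local energy balance
\begin{align*}
\BB_t(u;\phi)\coloneqq{}&\frac12\int_\Omega|u(t)|^2\phi(t)-\frac12\int_\Omega|u(0)|^2\phi(0)+\nu\int_0^t\!\!\int_\Omega\bigl(|\nabla u|^2+\Ric(u,u)\bigr)\phi\\
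&-\int_0^t\!\!\int_\Omega\Bigl(\tfrac12|u|^2\p_t\phi+\bigl((\tfrac12|u|^2+p)u-\tfrac\nu2\nabla|u|^2\bigr)\cdot\nabla\phi+\phi f\cdot u\Bigr).
\end{align*}
We call $u$ a \emph{suitable weak solution} if $(u,p)$ solves~\eqref{sys-riem} in the sense of distributions, $u(0)=u_0$, and
\begin{equation}\label{lei}
\BB_t(u;\phi)\le0\quad\text{for all }t\in[0,T]\text{ and all Lipschitz }\phi\ge0.
\end{equation}
In the flat case \eqref{lei} contains~\eqref{lei-flat}.

\begin{theorem}\label{T:main}
Let Assumptions~\ref{A:tri} and~\ref{A:slow} hold, and let $\nu>0$, $T>0$, $u_0\in H$, and $f\in L^2_tH$.
\begin{enumerate}
\item[\rm(i)] For every truncation $P$ of order $N\ge32$ and every smooth function $\phi$ on $[0,T]\times\Omega$,
\begin{equation}\label{rate}
\sup_{t\in[0,T]}|\BB_t(u_P;\phi)|\le C\Bigl(N^{-1/4}+\max_{n>N/2}|E_nu_0|_{L^2}\Bigr)\sup_{t\in[0,T]}|\phi(t)|_{C^m}.
\end{equation}
The constant $C$ depends only on $\Omega$, $\nu$, $T$, and on bounds for $|u_0|_{L^2}$ and $|f|_{L^2_tL^2}$.
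\item[\rm(ii)] Let $(P_j)$ be any sequence of truncations whose orders tend to infinity. Then $(u_{P_j})$ has weakly convergent subsequences in $L^2_tH$, and the limit of each of them is a suitable weak solution of~\eqref{sys-riem}.
\end{enumerate}
\end{theorem}

We prove the theorem in Section~\ref{sS:proof}, after two preparatory steps.

\subsection{Some preliminary results}
We first identify the error in the local energy balance.

\begin{lemma}\label{L:identity}
Let $P$ be a truncation and set $R_P\coloneqq(\Pi-P)F_P$. Then, for smooth~$\phi$,
\[
\BB_t(u_P;\phi)=\int_0^t(R_P,\phi u_P)\,\ed s.
\]
\end{lemma}

\begin{proof}
The pressure $p_P$ of $u_P$ satisfies $\nabla p_P=-(I-\Pi)F_P$. Hence $PF_P=F_P+\nabla p_P-R_P$, and \eqref{sys-gal} reads
\begin{equation}\label{gal-pde}
\p_tu_P+\nabla_{u_P}u_P+\nu\Delta_\Omega u_P+\nabla p_P=f+R_P.
\end{equation}
The field $u_P$ is smooth in space and absolutely continuous in time. We multiply~\eqref{gal-pde} by $\phi u_P$ and integrate by parts, using $\diver u_P=0$ and the Weitzenb\"ock formula $\Delta_\Omega=\nabla^*\nabla+\Ric$.
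\end{proof}

The energy estimate~\eqref{energy} bounds $|E_nu_P|_{L^2_tL^2}$ by $Cn^{-1}$. The following proposition improves this bound in every shell, including the last one.

\begin{proposition}\label{P:shell}
Let Assumption~\ref{A:slow} hold, and let $P$ be a truncation of order $N$. Given $F\in L^2_tL^1$, let $w$ solve
\[
\dot w+\nu Aw=-PF,\qquad w(0)=0.
\]
Then, for $16\le n\le N$,
\begin{equation}\label{shell}
|E_nw|_{L^2_tL^2}\le Cn^{-5/4}\bigl(|\Lambda w|_{L^2_tL^2}+\nu^{-1}|F|_{L^2_tL^1}\bigr),
\end{equation}
with $C$ depending only on $\Omega$.
\end{proposition}

\begin{proof}
Since $P$ commutes with $A$, we may choose the basis $(W_k)$ so that each $W_k$ is either in the range or in the kernel of $P$. Fix $n$ and define the \emph{untruncated} field
\[
G(t)\coloneqq-\int_0^t\ex^{-\nu n^2(t-s)}F(s)\,\ed s.
\]
By Young's inequality in time,
\begin{equation}\label{GL1}
|G|_{L^2_tL^1}\le(\nu n^2)^{-1}|F|_{L^2_tL^1}.
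\end{equation}

Write $w_k\coloneqq(w,W_k)$ and $G_k\coloneqq(G,W_k)$. Suppose that $PW_k=W_k$ and $0<\lambda_k\le n^2$. Then $\dot w_k+\nu\lambda_kw_k=\dot G_k+\nu n^2G_k$. Therefore $z\coloneqq G_k-w_k$, which vanishes at $t=0$, satisfies both
\[
\dot z+\nu n^2z=\nu(\lambda_k-n^2)w_k\qquad\text{and}\qquad\dot z+\nu\lambda_kz=\nu(\lambda_k-n^2)G_k.
\]
Applying Young's inequality to each of these equations, we obtain
\begin{equation}\label{compare}
|G_k|_{L^2(0,T)}\le2|w_k|_{L^2(0,T)},\qquad |w_k|_{L^2(0,T)}\le\frac{n^2}{\lambda_k}|G_k|_{L^2(0,T)}.
\end{equation}

Because $n-1\le N-1$, all the $W_k$ with $\lambda_k^{1/2}\le n-1$ are in the range of $P$. The first inequality in~\eqref{compare} thus gives
\begin{equation}\label{Glow}
|\Lambda S_{n-1}\Pi G|_{L^2_tL^2}\le2|\Lambda w|_{L^2_tL^2}.
\end{equation}
Since $w_k=0$ whenever $PW_k=0$, the second one gives $|E_nw|_{L^2_tL^2}\le2|E_n\Pi G|_{L^2_tL^2}$.

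Finally, we apply~\eqref{oneside} to $G(t)$ and integrate in time. By~\eqref{GL1} and~\eqref{Glow},
\[
|E_n\Pi G|_{L^2_tL^2}^2\le Cn^{-5/2}|\Lambda w|_{L^2_tL^2}^2+Cn^{3/2}\,\nu^{-2}n^{-4}|F|_{L^2_tL^1}^2,
\]
which proves~\eqref{shell}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{sS:proof}
\subsubsection{The error estimate}
We may suppose that $\sup_t|\phi(t)|_{C^m}\le1$. The function
\[
w(t)\coloneqq u_P(t)-\ex^{-\nu tA}Pu_0
\]
is the one in Proposition~\ref{P:shell} with $F=F_P$. By~\eqref{energy}, both $|\Lambda w|_{L^2_tL^2}$ and $|F_P|_{L^2_tL^1}$ are bounded. Also,
\[
\int_0^\infty|E_n\ex^{-\nu tA}Pu_0|_{L^2}^2\,\ed t\le\frac{|E_nu_0|_{L^2}^2}{2\nu(n-1)^2},\qquad n\ge2.
\]
Consequently,
\begin{equation}\label{ushell}
|E_nu_P|_{L^2_tL^2}\le C\bigl(n^{-5/4}+n^{-1}|E_nu_0|_{L^2}\bigr),\qquad16\le n\le N.
\end{equation}

We now split the error into interactions of shells. We have $E_nu_P=0$ for $n>N$, and $E_lR_P=0$ for $l<N$. For $l\ge N$, inequality~\eqref{cluster} yields
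\[
|E_lR_P|_{L^2}\le|E_l\Pi F_P|_{L^2}\le Cl\,|F_P|_{L^1}.
\]
By Assumption~\ref{A:tri}, for almost every time,
\[
|(R_P,\phi u_P)|\le\sum_{l\ge N}\sum_{n\le N}|(E_lR_P,\,E_l\phi E_nu_P)|\le C|F_P|_{L^1}\sum_{n\le N}\sum_{l\ge N}\frac{l\,|E_nu_P|_{L^2}}{(1+l-n)^4}.
\]
In this sum $l\le N(1+l-n)$, so that
\[
\sum_{l\ge N}l(1+l-n)^{-4}\le CN(1+N-n)^{-2}.
\]
We integrate in time and use the Cauchy--Schwarz inequality together with~\eqref{energy}. This gives
\begin{equation}\label{errsum}
\int_0^T|(R_P,\phi u_P)|\,\ed t\le C\sum_{n\le N}\frac{N}{(1+N-n)^2}\,|E_nu_P|_{L^2_tL^2}.
\end{equation}

The terms with $n\le N/2$ add up to at most $CN^{-1}N^{1/2}|u_P|_{L^2_tL^2}\le CN^{-1/2}$. For $n>N/2\ge16$ we use~\eqref{ushell}. Since $\sum_{n\le N}(1+N-n)^{-2}\le2$, these terms add up to at most
\[
C\Bigl(N^{-1/4}+\max_{n>N/2}|E_nu_0|_{L^2}\Bigr).
\]
In view of Lemma~\ref{L:identity}, this proves~(i).

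\subsubsection{Passing to the limit}\label{ssS:limit}
Write $u_j\coloneqq u_{P_j}$. Weakly convergent subsequences exist by~\eqref{energy}. We fix one, without relabeling, and call its limit $u$.

The projections $P_j$ commute with $\Lambda$, so they are uniformly bounded in $H^{-1}$. It follows from~\eqref{sys-gal} and~\eqref{energy} that $(\dot u_j)$ is bounded in $L^{4/3}((0,T),H^{-1})$. By the usual compactness argument (cf.~\cite[Chapter~3, Section~3]{Temam01}), $u$ has a weakly continuous representative with $u(0)=u_0$, and
\[
u_j\to u\text{ in }L^2_tL^2,\qquad u_j\rightharpoonup u\text{ in }L^2_tH^1,\qquad u_j(t)\rightharpoonup u(t)\text{ in }L^2\text{ for every }t.
\]
As $(u_j)$ is bounded in $L^{10/3}((0,T)\times\Omega)$, it converges to $u$ in $L^3((0,T)\times\Omega)$. Hence the pressures converge in $L^{3/2}((0,T)\times\Omega)$ to the pressure $p$ of $u$.

For a smooth field $v$ we have $(R_{P_j},v)=(F_{P_j},(\Pi-P_j)v)$, and $(\Pi-P_j)v\to0$ in $H^2\subset L^\infty$. So we can pass to the limit in~\eqref{gal-pde}, and $(u,p)$ solves~\eqref{sys-riem}.

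Let $\phi\ge0$ be smooth. Since $u_0\in L^2$, the right-hand side of~\eqref{rate} tends to zero, and so $\BB_t(u_j;\phi)\to0$. The terms
\[
\int_\Omega|u_j(t)|^2\phi(t)\qquad\text{and}\qquad\int_0^t\!\!\int_\Omega|\nabla u_j|^2\phi
\]
are lower semicontinuous under the convergences above. All the other terms of $\BB_t(u_j;\phi)$ converge, including the initial one, because $P_ju_0\to u_0$ in $L^2$. Therefore $\BB_t(u;\phi)\le0$.

A Lipschitz function $\phi\ge0$ is a uniform limit of smooth nonnegative functions whose first derivatives are uniformly bounded and converge almost everywhere. By dominated convergence, \eqref{lei} holds for such $\phi$ as well.
\qed

\section{Dissipation defect and energy spectrum}\label{S:conseq}
Theorem~\ref{T:main} also identifies the amount by which~\eqref{lei} fails to be an equality. For a weak solution $u$, define the distribution $\DD(u)$ on $(0,T)\times\Omega$ by
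\[
\langle\DD(u),\phi\rangle\coloneqq-\BB_T(u;\phi),\qquad\phi\in C_c^\infty((0,T)\times\Omega).
\]
On the Torus this is the defect studied by Duchon and Robert~\cite{DuchonRobert00}.

\begin{corollary}\label{C:defect}
Let $u_j\rightharpoonup u$ be a subsequence as in Theorem~\ref{T:main}{\rm(ii)}. Then
\[
\nu|\nabla(u_j-u)|^2\longrightarrow\DD(u)\quad\text{in the sense of distributions.}
\]
In particular, $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}(O)$ for every open set $O\subseteq(0,T)\times\Omega$ in which $u$ satisfies the local energy equality.
\end{corollary}

\begin{proof}
Let $\phi\in C_c^\infty((0,T)\times\Omega)$. The convergences in Section~\ref{ssS:limit} give
\[
\BB_T(u_j;\phi)-\BB_T(u;\phi)=\nu\int_0^T\!\!\int_\Omega|\nabla(u_j-u)|^2\phi+o(1),
\]
and $\BB_T(u_j;\phi)\to0$ by~\eqref{rate}.
\end{proof}

\begin{remark}
The proof of Proposition~\ref{P:shell} is unchanged if $P=\Pi$ and $N=\infty$. Hence every weak solution in $L^\infty((0,T),H)\cap L^2_tH^1$, however it was constructed, satisfies
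\[
\int_0^T\bigl|E_n\bigl(u(t)-\ex^{-\nu tA}u_0\bigr)\bigr|_{L^2}^2\,\ed t\le Cn^{-5/2},\qquad n\ge16.
\]
This may be compared with the decay $n^{-2}$ of the time-averaged energy spectrum in~\cite{BiryukCraig12}.
\end{remark}

\section{Examples}\label{S:examples}
We check the assumptions first on the Torus, where only elementary tools are needed, and then on a general closed manifold. After that we turn to domains with boundary.

In both cases Assumption~\ref{A:slow} will follow from the form of the wave propagator for short times. Write $\rho=\rho(x,y)$ for the distance in $\Omega$. Suppose that there are $\delta\in(0,1]$ and bounded matrix-valued functions $U(x,y)$ and $V(t,x,y)$ with the following property. For every $g\in C_c^\infty(-\delta,\delta)$, the operator $\int g(t)\Lambda^{-1}\sin(t\Lambda)\,\ed t$ has the kernel
\begin{equation}\label{wave}
\frac{g(\rho)-g(-\rho)}{4\pi\rho}\,U(x,y)+\int_\rho^\delta\bigl(g(t)-g(-t)\bigr)V(t,x,y)\,\ed t
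\end{equation}
when $\rho<\delta$, and the kernel is zero when $\rho\ge\delta$.

\begin{proposition}\label{P:wave}
The representation~\eqref{wave} implies Assumption~\ref{A:slow}.
\end{proposition}

We postpone the proof to the Appendix, Section~\ref{sApx:wave}.

\subsection{Torus}\label{sS:torus}
Let $\Omega=\R^3/\Gamma$, for any lattice $\Gamma$. The eigenfields of $\Lambda$ are the fields $a\,\ex^{\im\xi\cdot x}$, with $\xi$ in the dual lattice, and the eigenvalues are the numbers $|\xi|$.

\noindent
{\bf Checking Assumption~\ref{A:tri}.}
Write $\phi=\sum_k\phi_k\ex^{\im k\cdot x}$. If $|\xi|\in(n-1,n]$ and $|\xi+k|\in(l-1,l]$, the triangle inequality gives $|l-n|<|k|+1$. So $E_l\ex^{\im k\cdot x}E_n=0$ unless $1+|l-n|\le2+|k|$. Hence
\[
\|E_l\phi E_n\|\le(1+|l-n|)^{-4}\sum_k(2+|k|)^4|\phi_k|\le C(1+|l-n|)^{-4}|\phi|_{C^6}.
\]

\noindent
{\bf Checking Assumption~\ref{A:slow}.}
Take $\delta\le1$ smaller than the injectivity radius. For $0<t<\delta$, Kirchhoff's formula reads
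\[
\bigl(\Lambda^{-1}\sin(t\Lambda)G\bigr)(x)=\frac1{4\pi t}\int_{|y-x|=t}G(y)\,\ed S(y).
\]
Since the sine is odd, \eqref{wave} holds with $U=I$ and $V=0$. We then apply Proposition~\ref{P:wave}.

\noindent
{\bf Conclusion.}
Every limit of the Fourier--Galerkin approximations with $|k|\le N$ is a suitable weak solution. If in addition $f\in L^q((0,T)\times\Omega)$ for some $q>\frac52$, then the main theorem of~\cite{CKN82} applies to it. Its singular set in $(0,T)\times\Omega$ therefore has zero one-dimensional parabolic Hausdorff measure.

\subsection{Closed manifolds}\label{sS:closed}
Let $\Omega$ be any closed three-dimensional Riemannian manifold.

\noindent
{\bf Checking Assumption~\ref{A:tri}.}
By~\cite{Seeley67}, $\Lambda$ is a pseudodifferential operator of order one whose principal symbol is the scalar $|\xi|$. Its commutator with an operator of order zero is thus again of order zero. In particular, the fourth iterated commutator of $\Lambda$ with $\phi$ is bounded in $L^2$, with norm at most $C|\phi|_{C^m}$ for some fixed $m$.

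For any operator $B$ of order zero,
\[
(l-n)E_lBE_n=E_l[\Lambda,B]E_n-(\Lambda-l)E_lBE_n+E_lBE_n(\Lambda-n).
\]
Since $\|(\Lambda-n)E_n\|\le1$ for all $n$, we obtain
\[
(|l-n|-2)\,\|E_lBE_n\|\le\|E_l[\Lambda,B]E_n\|.
\]
Using this four times proves the assumption for $|l-n|\ge3$. For $|l-n|\le2$ it follows from $\|E_l\phi E_n\|\le|\phi|_{L^\infty}$.

\noindent
{\bf Checking Assumption~\ref{A:slow}.}
We use Hadamard's description of the fundamental solution of a wave equation in four space-time dimensions; see~\cite[Chapters~4 and~5]{Friedlander75} or~\cite[Chapter~2]{BGP07}. Applied to $\p_t^2+\Delta_\Omega$, and by compactness of $\Omega$, it provides $\delta\in(0,1]$ such that the retarded fundamental solution, for $0<t<\delta$, is
\[
\frac1{2\pi}\,U(x,y)\,\delta_0(t^2-\rho^2)+V(t,x,y)\,\mathbf 1_{\{\rho<t\}}.
\]
Here $\delta_0$ is the Dirac mass, and $U$ and $V$ are bounded. This is the kernel of $\Lambda^{-1}\sin(t\Lambda)$. Since $\delta_0(t^2-\rho^2)=\delta_0(t-\rho)/(2\rho)$ for $t>0$, we arrive at~\eqref{wave}, and Proposition~\ref{P:wave} applies.

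\noindent
{\bf Conclusion.}
Theorem~\ref{T:main} and Corollary~\ref{C:defect} hold on every closed three-dimensional Riemannian manifold.

\subsection{Rectangle and Cylinder}\label{sS:rect}
Let $\Omega=I_1\times I_2\times I_3$, where each factor is an interval $(0,a_i)$ or a circle, and at least one factor is an interval. On $\p\Omega$ we impose the Lions boundary conditions
\begin{equation}\label{lions}
u\cdot\nnn=0,\qquad(\curl u)\times\nnn=0,
\end{equation}
where $\nnn$ is the unit normal. Now $H\coloneqq\{u\in L^2\mid\diver u=0,\ u\cdot\nnn=0\}$.

Replacing each interval by the circle $\R/2a_i\Z$, we obtain a torus $\widetilde\Omega$. Let $\GG$ be the group generated by the reflections $x_i\mapsto-x_i$ in the replaced directions. It acts on vector fields by push-forward, and the action commutes with $\Lambda$, with $\Pi$, and with the map $u\mapsto\nabla_uu$. Extension by reflection identifies $H$ with the subspace $\widetilde H_\GG$ of invariant fields in $\widetilde H\coloneqq H(\widetilde\Omega)$.

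Across each face of $\Omega$, the normal component of a smooth invariant field is odd and the tangential components are even. Such a field therefore satisfies~\eqref{lions}. It follows that the invariant eigenfields in $\widetilde H$ restrict to a complete system of eigenfields of the Stokes operator of $\Omega$ under~\eqref{lions}.

Let $P$ be the projection onto the first $j$ of these eigenfields, where $\lambda_j>0$, and let $N\coloneqq\lceil\lambda_j^{1/2}\rceil$. Define $\widetilde P$ to be $P$ on $\widetilde H_\GG$, to be $S_N$ on $\widetilde H\ominus\widetilde H_\GG$, and to be zero on the orthogonal complement of $\widetilde H$. Then $\widetilde P$ is a truncation of order $N$ on $\widetilde\Omega$. The extension of $u_P$ solves~\eqref{sys-gal} on $\widetilde\Omega$, with the truncation $\widetilde P$ and the extended data.

Finally, the even extension of a Lipschitz function on $[0,T]\times\overline\Omega$ is Lipschitz. For invariant fields and even test functions, the balance $\BB_t$ on $\widetilde\Omega$ equals the order of $\GG$ times the same expression on $\Omega$.

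\noindent
{\bf Conclusion.}
By Section~\ref{sS:torus}, every limit of the Galerkin approximations under Lions boundary conditions is a weak solution that satisfies~\eqref{lei}. The test function $\phi$ need not vanish on $\p\Omega$.

\subsection{Hemisphere}
Let $\Omega=\{x\in\Sp^3\mid x_4>0\}$, with the boundary conditions~\eqref{lions}. We take $\widetilde\Omega=\Sp^3$ and let $\GG$ be generated by $x_4\mapsto-x_4$. The argument of Section~\ref{sS:rect} applies, with Section~\ref{sS:closed} in the place of Section~\ref{sS:torus}.

\noindent
{\bf Conclusion.}
Every limit of the Galerkin approximations is a weak solution that satisfies~\eqref{lei} up to the boundary.

\begin{remark}\label{R:limits}
Two cases are not covered. The first is the truncation to cubes $\max_i|k_i|\le N$ on the Torus. These spaces are not spectral subspaces for intervals of eigenvalues, and their flat faces lack the curvature behind Assumption~\ref{A:slow}. The second is the Stokes eigenbasis of a general bounded domain, for instance under no-slip conditions. There, substitutes for Assumptions~\ref{A:tri} and~\ref{A:slow} would be needed up to the boundary, and we have not proven them.
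\end{remark}

\medskip
\appendix
\addcontentsline{toc}{section}{Appendix}
\begin{center}
{\sc --- Appendix ---}
\end{center}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{theorem}{0}
\setcounter{equation}{0}
\numberwithin{equation}{section}

\subsection{Proof of Proposition~\ref{P:wave}}\label{sApx:wave}
Take an even, nonnegative, nonzero function $\theta\in C_c^\infty(-\frac\delta2,\frac\delta2)$. Since $\delta\le1$, the integral $\int\theta(t)\cos(ts)\,\ed t$ is positive for $|s|\le1$. For a large enough constant $c$, the Schwartz function
\[
\chi(s)\coloneqq c\Bigl(\int\theta(t)\cos(ts)\,\ed t\Bigr)^2=\int\eta(t)\ex^{\im ts}\,\ed t,\qquad\eta\coloneqq c\,\theta*\theta\in C_c^\infty(-\delta,\delta),
\]
is nonnegative and satisfies $\chi\ge1$ on $[-1,1]$.

For $0\le r\le1$, the operators $\chi'(\Lambda-r)\CC$ are uniformly bounded from $H^{-2}\supset L^1$ into $H^2\subset L^\infty$. So we may suppose that $r\ge1$. Put $h(t)\coloneqq\im t\,\eta(t)\ex^{-\im rt}$. By the Leibniz rule,
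\begin{equation}\label{hk}
|h^{(k)}(t)|\le C_k\bigl(r^{k-1}+r^k|t|\bigr),\qquad k\ge1.
\end{equation}
We have $\chi'(s-r)+\chi'(-s-r)=2\int h(t)\cos(ts)\,\ed t$. For $j\in\{0,2\}$ and $k\coloneqq2j+1$, integrating by parts $k$ times gives
\begin{equation}\label{parts}
\Lambda^{2j}\chi'(\Lambda-r)=-2\int h^{(k)}(t)\,\Lambda^{-1}\sin(t\Lambda)\,\ed t-\Lambda^{2j}\chi'(-\Lambda-r).
\end{equation}
The last operator is bounded from $H^{-2}$ into $H^2$ uniformly in $r$, because $\chi'$ decays rapidly.

The kernel of the integral in~\eqref{parts} is given by~\eqref{wave} with $g=h^{(k)}$. By~\eqref{hk}, the term containing $V$ is bounded by $Cr^k$. For the term containing $U$, we distinguish two cases. If $\rho\ge1/r$, then
\[
\rho^{-1}|h^{(k)}(\rho)-h^{(k)}(-\rho)|\le C\bigl(r^{k-1}\rho^{-1}+r^k\bigr)\le Cr^k.
\]
If $\rho<1/r$, the mean value inequality gives
\[
\rho^{-1}|h^{(k)}(\rho)-h^{(k)}(-\rho)|\le2\sup_{|t|\le\rho}|h^{(k+1)}(t)|\le C\bigl(r^k+r^{k+1}\rho\bigr)\le Cr^k.
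\]
Hence the field $v\coloneqq\chi'(\Lambda-r)G$ satisfies
\[
|v|_{L^\infty}\le Cr|G|_{L^1},\qquad|\Delta_\Omega^2v|_{L^\infty}\le Cr^5|G|_{L^1}.
\]
Since $\chi'(\Lambda-r)\CC G=\CC v$, Lemma~\ref{L:interp} below yields $|\chi'(\Lambda-r)\CC G|_{L^\infty}\le Cr^3|G|_{L^1}$.
\qed

\subsection{An interpolation inequality}
\begin{lemma}\label{L:interp}
For all $r\ge1$ and all smooth vector fields $v$ on $\Omega$,
\[
|\CC v|_{L^\infty}\le C\bigl(r^2|v|_{L^\infty}+r^{-2}|\Delta_\Omega^2v|_{L^\infty}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ smaller than the injectivity radius, and let $x\in\Omega$. We take normal coordinates on the ball of radius $\varepsilon/r$ centered at $x$, and dilate them by the factor $r$. The components of $v$ become a function $\tilde v$ on the Euclidean ball $B_\varepsilon$. The operator $r^{-4}\Delta_\Omega^2$ becomes an elliptic system of order four on $B_\varepsilon$. Its ellipticity constant, and the bounds on its coefficients and their derivatives, are uniform in $x$ and $r$. The interior elliptic estimate and the embedding $H^4\subset C^2$, valid in dimension three, give
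\[
|\tilde v|_{C^2(B_{\varepsilon/2})}\le C|\tilde v|_{H^4(B_{\varepsilon/2})}\le C\bigl(|v|_{L^\infty}+r^{-4}|\Delta_\Omega^2v|_{L^\infty}\bigr).
\]
As $\CC$ is a differential operator of order two, $|\CC v(x)|\le Cr^2|\tilde v|_{C^2(B_{\varepsilon/2})}$.
\end{proof}

\end{document}
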